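\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def\A{{\cal A}}
\def\B{{\cal B}}
\def\C{{\cal C}}
\def\D{{\cal D}}
\def\E{{\cal E}}
\def\M{{\cal M}}
\def\U{{\cal U}}
\def\V{{\cal V}}
\def\W{{\cal W}}
\def\X{{\cal X}}
\def\Y{{\cal Y}}
\def\Z{{\cal Z}}
\def\EE{\mathbb E}
\let\cl=\overline
\def\step#1{\vskip 1.5ex\noindent{\em #1\ }}
\newtheorem{theorem}{Theorem}

\title{Two-fold distally simple automorphisms\\ are distally simple of all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that if every non-product ergodic two-fold self-joining of a weakly
mixing automorphism is distal over its marginals, then all its pairwise
independent self-joinings are product measures.
\end{abstract}

Let $T$ be a weakly mixing automorphism of a standard probability space
$(X,\mu)$. It is {\em pairwise independently determined} (PID) if, for every
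$n$, its only pairwise independent $n$-fold self-joining is $\mu^{\otimes n}$.
It is {\em two-fold distally simple} if every ergodic two-fold self-joining
other than $\mu\otimes\mu$ is a distal extension of its first coordinate, and
{\em distally simple} if it is also PID (see \cite{LPR}). Requiring isometric
extensions gives two-fold quasi-simplicity \cite{RT}, and requiring
isomorphisms gives two-fold simplicity \cite{JR}.

We settle the question whether, in this definition, PID is automatic. It is a
case of the problem of del Junco and Rudolph \cite{JR}, who asked whether weak
mixing and zero entropy imply PID. That problem (see \cite{Ko} for a recent
account) is not solved here. PID is known for singular spectrum \cite{Ho} and
for automorphisms simple of order three \cite{GHR}. For two-fold minimal
self-joinings it follows from \cite{GHR,Ry97} and the recent solution of
Rokhlin's problem \cite{O}. The closest result is that of Ryzhikov and
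Thouvenot \cite{RT}, who showed that quasi-simplicity of order two implies all
orders for weakly mixing {\em flows}. We use none of these results.

\vskip 1ex
All systems below are standard and invertible, and the transformation of an
auxiliary system is denoted by $S$. Factors are invariant $\sigma$-algebras. A
map is identified with the $\sigma$-algebra it generates, and $x\in\C$ means
that $x$ is $\C$-measurable. A {\em copy} is a factor map onto $(X,\mu,T)$. If
$\C$ is a factor of an ergodic system $\Omega$, we write $\cl\C$ for the largest
factor which is distal over $\C$, and call $\C$ {\em closed} if $\cl\C=\C$. We
need the following facts from the Furstenberg--Zimmer theory \cite{F,Zi,G}.

\begin{itemize}
\item[(a)] The operation $\C\mapsto\cl\C$ is increasing and idempotent. A factor
$\C$ is closed if and only if $\Omega$ is weakly mixing over $\C$, that is,
$\Omega\times_\C\Omega$ is ergodic. In that case $\Omega\times_\C\Omega'$ is
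ergodic for every ergodic extension $\Omega'$ of $\C$. It follows that $\Omega'$
is closed in $\Omega\times_\C\Omega'$, and that relative products of weakly
mixing extensions of $\C$ are weakly mixing over $\C$.
\item[(b)] If a factor $\E\supset\C$ is weakly mixing over $\C$, then $\E$ and
$\cl\C$ are independent over $\C$.
\item[(c)] If $\C\subset\E$, the closure of $\C$ computed in the system $\E$ is
$\E\cap\cl\C$, and $\EE(\,\cdot\mid\E)$ maps $L^2(\cl\C)$ into itself. (Apply
(b) to the closure of $\C$ in $\E$.)
\end{itemize}

By (c), a relation $x\in\cl\C$ is not affected by passing to an ergodic
extension. We also use the fact that if a system has countably many given
ergodic factors, almost every ergodic component induces the original measure on
each of them.

\begin{theorem}
A weakly mixing two-fold distally simple automorphism is PID, and hence distally
simple. In particular, for weakly mixing automorphisms, quasi-simplicity of
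order two implies quasi-simplicity of all orders.
\end{theorem}

From a non-trivial pairwise independent joining we shall construct an affine
automorphism of a compact abelian group which is not disjoint from $T$. Steps 2
and 3 are modelled on Hrushovski's group configuration theorem, with distal
closure in place of algebraic closure, and Step 4 on the Hrushovski--Pillay
description of one-based groups (see \cite{P}). No result of model theory is
needed. The maximal choice in Step 5 is of the kind used for sated extensions
\cite{A}.

\vskip 1ex
{\em Proof.\ } Let $T$ be weakly mixing and two-fold distally simple. We may
assume that $X$ is not a point.

\step{1. Independence or measurability.}
Call an extension $\M\supset\C$ {\em small} if it is isomorphic over $\C$ to an
extension $\M'$ with $\C\subset\M'\subset\cl{\C\vee x}$, for a copy $x$ in some
ergodic system. Let $\C\subset\E$ be factors of an ergodic system $\Omega$. We
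claim the following.

\begin{itemize}
\item[(i)] If a copy $x$ is independent of $\E$, it is independent of $\cl\E$.
Moreover $\cl{\C\vee x}$ and $\cl\E$ are then independent over $\cl\C$, so their
intersection is $\cl\C$.
\item[(ii)] A copy is either independent of $\E$ or $\cl\E$-measurable.
\item[(iii)] If a factor $\M\supset\C$ is small over $\C$, then either
$\M\subset\cl\E$, or $\M$ and $\cl\E$ are independent over $\cl\C$.
\end{itemize}

For (i), $\E\vee x$ is weakly mixing over $\E$, and (b) gives the first
assertion. The relative square of $\cl\E\vee x$ over $\cl\C\vee x$ is the
product of $X$ with the ergodic system $\cl\E\times_{\cl\C}\cl\E$, so it is
ergodic. By (b), for $F\in L^2(\cl\E)$,
$$\EE(F\mid\cl{\C\vee x})=\EE(F\mid\cl\C\vee x)=\EE(F\mid\cl\C).$$

Property (ii) is a familiar feature of distal simplicity. Suppose that $x$ is
not independent of $\E$, and let $x,x'$ be the two copies it defines in the
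ergodic system $\Omega\times_{\cl\E}\Omega$. For some real $f$ of mean zero,
$\EE[f(x)f(x')]=\|\EE(f(x)\mid\cl\E)\|_2^2>0$. So $(x,x')$ is a non-product
ergodic self-joining, and $x'\in\cl x$. Since the first coordinate $\Omega$ is
closed by (a), $x'$ is measurable with respect to it. By relative independence,
$x'$ is $\cl\E$-measurable, and so is $x$.

For (iii), join $\Omega$ over $\M\simeq\M'$ with the system in the definition of
smallness, and take an ergodic component. There $\M\subset\cl{\C\vee x}$, and
the alternative follows from (ii) and (i). It descends to $\Omega$ by (c) and
(b): for $F\in L^2(\Omega)$, the function $\EE(F\mid\cl\C)$ is the same whether
the closure is computed in $\Omega$ or in the extension.

We also note that {\em $T$ has zero entropy}. Otherwise, by Sinai's theorem, $X$
has two independent non-trivial Bernoulli factors $\C$ and $\C'$. By (ii),
$\cl\C$ is the whole $\sigma$-algebra, while by (b) it is independent of $\C'$.

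\step{2. Three factors, each determined by the other two.}
Suppose from now on that $T$ is not PID. Take a non-product pairwise independent
self-joining of the least possible order $n\ge3$. Any $n-1$ coordinates are
independent. As $X^{n-1}$ is ergodic, we may assume that the joining is ergodic.
Call this system $\Omega_0$, let $x,y,z$ be three of its coordinates, and let
$\A_0$ be generated by the others. By (ii), each of $x,y,z$ lies in the closure
of the factor generated by $\A_0$ and the other two.

We construct successive ergodic extensions $\Omega_m$, with increasing factors
$\A_m$, such that $\A_m,x,y$ are independent. The same then holds with any two
of $x,y,z$. For instance $z\in\cl{\A_m\vee x}$ would give $y\in\cl{\A_m\vee x}$,
so $z$ is independent of $\A_m\vee x$. Each stage of the construction singles
out one of $x,y,z$, and each is singled out infinitely often. We describe a
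stage which singles out $z$.

Let $\Omega'$ be the relative square of $\Omega_m$ over $\cl{\A_m\vee z}$.
Identify $\Omega_m$ with the first coordinate, and let $x',y'$ be the copies
defined by $x,y$ in the second. Then
\begin{equation}\label{one}
x'\ \hbox{is independent of }\Omega_m,\qquad
\cl{\A_m\vee x'\vee y'}=\cl{\A_m\vee z\vee x'}.
\end{equation}
Put $\D=\cl{\A_m\vee x\vee x'}$. The copy $y$ is independent of $\D$, and by
symmetry so is $y'$. But $y'\in\cl{\A_m\vee x'\vee z}\subset\cl{\D\vee y}$, so
$y$ and $y'$ are not independent over $\D$. Hence there are bounded real
functions $g_1,g_2$ of mean zero with $\EE(g_1(y)g_2(y')\mid\D)\ne0$.

Let $\Omega_{m+1}=\Omega'\times_\D\Omega'$. Identify $\Omega'$ with the first
coordinate, let $p,q$ be the copies defined by $y,y'$ in the second, and set
$\A_{m+1}=\A_m\vee p\vee q$. We have
$$\EE[g_1(y)g_2(y')g_1(p)g_2(q)]>0,$$
so $y'\in\cl{y\vee p\vee q}$ by (ii). Consequently
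$x'\in\cl{\A_m\vee y'\vee z}\subset\cl{\A_{m+1}\vee x\vee y}$. Now $y$ is
independent of the second coordinate, which contains $\A_{m+1}$, $x$ and $x'$.
By (i) we can therefore drop $y$ from the last closure. Thus
\begin{equation}\label{two}
x'\in\cl{\A_{m+1}\vee x},\qquad y'\in\cl{\A_{m+1}\vee y}.
\end{equation}
The copy $p$ is independent of $\Omega'$, so $\A_m,x,y,x',p$ are independent. If
$q$ were in $\cl{\A_m\vee x\vee y\vee p}$, then by (\ref{two}) so would be $x'$,
which is impossible. Hence $\A_m,x,y,p,q$ are independent, and the stage is
complete.

In the inverse limit of the $\Omega_m$, which is ergodic, put
$$\A=\bigvee_m\cl{\A_m},\qquad \X=\bigvee_m\cl{\A_m\vee x},$$
and define $\Y,\Z$ in the same way from $y,z$. Let $\E=y\vee\bigvee_m\A_m$. The
copy $x$ is independent of $\E$, hence of $\cl\E\supset\Y\vee\cl\A$. By (i),
$\EE(F\mid\cl\E)$ is $\A$-measurable for $F\in L^2(\cl{\A_m\vee x})$, and so for
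all $F\in L^2(\X)$. This shows that $\X$ and $\Y$ are independent over $\A$, and
that $\X\cap\cl\A=\A$. By symmetry, {\em $\X,\Y,\Z$ are weakly mixing over $\A$
and pairwise independent over $\A$, and each of $x,y,z$ is independent of $\A$.}

Next, $\EE(\,\cdot\mid\X\vee\Y)$ maps $L^2(\Z)$ into itself. It suffices to
consider $H\in L^2(\cl{\A_m\vee z})$ for a stage $m$ which singles out $z$. Such
an $H$ is measurable for the closures of both $\A_m\vee x\vee y$ and
$\A_m\vee x'\vee y'$. By (\ref{two}), these two factors lie in $\X\vee\Y$. So by
(c), $\EE(H\mid\X\vee\Y)$ is also measurable for both closures. By (\ref{one})
and (i), their intersection is $\cl{\A_m\vee z}\subset\Z$, as required. The same
holds after permuting $\X,\Y,\Z$.

Now define
$$\U=\X\cap(\Y\vee\Z),\qquad \V=\Y\cap(\X\vee\Z),\qquad \W=\Z\cap(\X\vee\Y).$$
For bounded $F\in\X$, $G\in\Y$, $H\in\Z$, the previous paragraph gives
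\begin{equation}\label{three}
\EE[FGH]=\EE\bigl[\EE(F\mid\U)\,\EE(G\mid\V)\,\EE(H\mid\W)\bigr].
\end{equation}
By independence over $\A$, we have
$\EE(F\mid\U)\EE(G\mid\V)=\EE(FG\mid\U\vee\V)$. If $H\in\W$, then (\ref{three})
says that $H-\EE(H\mid\U\vee\V)$ is orthogonal to $L^2(\X\vee\Y)$. As it belongs
to this space, it vanishes. By symmetry,
\begin{equation}\label{four}
\U\vee\V=\V\vee\W=\U\vee\W.
\end{equation}
Finally, since $\Omega_0$ is not a product, (\ref{three}) gives a bounded $g$
with
\begin{equation}\label{five}
\int g\,d\mu=0,\qquad \EE(g(y)\mid\V)\ne0.
\end{equation}
In particular $\V\ne\A$.

\step{3. The fibres are compact abelian groups.}
Denote by $\alpha$ the point of the base $\A$. By Rokhlin's skew product
theorem, $\U,\V,\W$ are generated over $\A$ by fibre coordinates $u,v,w$, each
independent of $\alpha$. We write $u\circ S=c_\alpha u$ and
$w\circ S=d_\alpha w$. Both $u$ and $w$ are independent of $(\alpha,v)$. So by
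(\ref{four}), $w=\phi(u)$, where $\phi=\phi_{\alpha,v}$ is an isomorphism of
probability spaces. We may take these two fibres to be the same space $I$, and
view $\phi$ as a random element of the Polish group ${\rm Aut}(I)$. It satisfies
$\phi\circ S=d_\alpha\phi\,c_\alpha^{-1}$. Also by (\ref{four}),
$v=v_\alpha(u,w)$. Hence $v=v_\alpha(u,\phi(u))$ for almost every $u$, and
$\V=\A\vee\phi$. Let $\pi_\alpha$ be the law of $\phi$ given $\alpha$.

Consider the relative product over $\A$ of $\U,\U,\W,\W$, with fibre coordinates
$u,u',w,w'$. It contains four extensions of $\A$ isomorphic to $\V$, given by
$$v_1=v_\alpha(u',w),\quad v_2=v_\alpha(u',w'),\quad
v_3=v_\alpha(u,w'),\quad v_4=v_\alpha(u,w).$$
Replacing successively $w',u',w$ by $v_3,v_2,v_1$, we see that $u,v_1,v_2,v_3$
are independent over $\A$ and generate the system over $\A$. So $\A$ and
$\E=\A\vee v_1\vee v_2\vee v_3$ are closed. By symmetry, any three of the $v_i$
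are independent over $\A$.

Take a bounded real non-zero $G\in\V$ with $\EE(G\mid\A)=0$, and let $N_\alpha$
be the integral operator with kernel $G(\alpha,v_\alpha(u,w))$. Then
$$\EE\prod_{i=1}^4G(\alpha,v_i)=\EE\,\|N_\alpha N_\alpha^*\|_{\rm HS}^2>0,$$
so $v_4$ is not independent of $\E$ over $\A$. Since
$\V\subset\cl{\A\vee y}$ is small over $\A$, (iii) gives $v_4\in\E$.

Write $\phi_i=\phi_{\alpha,v_i}$. We have
$\phi_4(u)=w=\phi_1\phi_2^{-1}\phi_3(u)$. As $u$ is independent of $\E$ and all
four $\phi_i$ are $\E$-measurable,
$$\phi_4=\phi_1\phi_2^{-1}\phi_3\quad\hbox{almost surely.}$$
Given $(\alpha,\phi_1,\phi_2)$, both $\phi_3$ and $\phi_4$ have law
$\pi_\alpha$. So $\phi_1\phi_2^{-1}$ lies in the closed subgroup $K_\alpha$ of
those elements whose left translation preserves $\pi_\alpha$. This group is
compact, since $K_\alpha\subset CC^{-1}$ for any compact set $C$ with
$\pi_\alpha(C)>1/2$. Thus $\pi_\alpha$ is $K_\alpha$-invariant and carried by
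one coset $K_\alpha\phi_2$, so it is the Haar measure of that coset.

Let $\B$ be a new extension of $\A$ isomorphic to $\V$, with variable $\phi_0$,
and consider the ergodic system $\B\times_\A\Y$. In it $\B$ is closed, $y$ is
independent of $\B$, and $\cl{\B\vee y}$ is the whole $\sigma$-algebra. Given
$\B$, the element $\gamma=\phi\phi_0^{-1}$ is Haar distributed in $K_\alpha$.
Moreover $\gamma\circ S=d_\alpha\gamma d_\alpha^{-1}$, and
$\B\vee\gamma=\B\vee\V$ is small over $\B$.

In the relative square of $\B\vee\gamma$ over $\B$, with coordinates
$\gamma,\gamma'$, put $\gamma''=\gamma'\gamma\gamma'^{-1}$. Then
$\B\vee\gamma''$ is a factor, isomorphic over $\B$ to $\B\vee\gamma$. A
non-trivial compact group has a non-constant continuous class function, so
$\gamma$ and $\gamma''$ are not independent over $\B$. By (iii), $\gamma''$ is
measurable for the closed factor $\B\vee\gamma$. So for almost every $\gamma$
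the continuous map $\gamma'\mapsto\gamma'\gamma\gamma'^{-1}$ is constant on
$K_\alpha$. Hence $K_\alpha$ is abelian for almost every $\alpha$.

We restate the outcome with a fixed ambient group. Call a probability on a
compact metrizable abelian group {\em flat} if it is the Haar measure of a coset
of a closed subgroup. Equivalently, its Fourier coefficients all have modulus
$0$ or $1$. A {\em model} $(\Omega,\B,x,k)$ consists of:
\begin{itemize}
\item an ergodic system $\Omega$ with a closed factor $\B$;
\item a copy $x$, independent of $\B$, such that $\cl{\B\vee x}$ is the whole
$\sigma$-algebra;
\item a map $k$ from $\Omega$ to a compact metrizable abelian group $\Gamma$,
with $k\circ S=\sigma k$ for an automorphism $\sigma$ of $\Gamma$, whose law
given $\B$ is almost surely flat.
\end{itemize}

{\em There is a model in which $x$ is not independent of $\B\vee k$.} Indeed,
there are measurable functions $\chi_i(\alpha,\gamma)$, $i\in\mathbb N$, which
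list the characters of $K_\alpha$. To obtain them, identify the fibres
measurably with a fixed probability space. The pairs $(\alpha,\chi)$, with
$\chi\in L^2$ unimodular and almost everywhere multiplicative, then form a Borel
set with countable sections, and the Lusin--Novikov theorem applies. Put
$k=(\chi_i\circ S^j)_{i,j}\in\mathbb T^{\mathbb N\times\mathbb Z}$, with
$\sigma$ the shift. Since $S$ acts between the fibres by group isomorphisms, $k$
is, given $\B$, an injective continuous homomorphism of $\gamma$. So
$(\B\times_\A\Y,\B,y,k)$ is a model with $\B\vee k=\B\vee\V$, and (\ref{five})
gives the assertion.

\step{4. Joining models.}
{\em Given countably many models $(\Omega_i,\B_i,x_i,k_i)$ and an ergodic
joining $\B_*$ of the $\B_i$, there is a model $(\Omega,\B,x,(k_i)_i)$ which
extends every $\Omega_i$, with $x_i=x$ and $\B\supset\B_*$, and in which
$\Omega_i$ and $\B$ are independent over $\B_i$.}

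To see this, adjoin each $\Omega_i$ to the ergodic system $\B_*\times X$,
relatively independently over $\B_i\times X$. Let $\Omega$ be a typical ergodic
component, and put $\B=\cl{\B_*}$. By (i), $x$ is independent of $\B$. Since
$\Omega_i\subset\cl{\B_i\vee x}$, (i) and (b) give
$$\EE(F\mid\B)=\EE(F\mid\cl{\B_i})=\EE(F\mid\B_i)\qquad(F\in L^2(\Omega_i)).$$
So each $k_i$ has a flat law given $\B$. It remains to prove the same for their
joint law. By induction and the Fourier criterion, it suffices to treat a pair
$k=(k_1,k_2)$. Denote its conditional law by $\eta_\beta$, where $\beta$ is the
point of the base $\B$.

If $k_1$ and $k_2$ are independent over $\B$, there is nothing to prove.
Otherwise there are a character $\psi$ and a set $D\in\B$ of positive measure
such that, for $\beta\in D$, the function
$$\Phi_\beta(a)=\EE(\psi(k_2)\mid\beta,\ k_1=a)$$
is not constant on the coset $C_\beta$ carrying $k_1$. By flatness,
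$\EE(\psi(k_2)\mid\B)=0$ on $D$.

Define a joining $(\omega_1,\dots,\omega_4)$ of four copies of $\Omega$ over
$\B$ as follows. Given $\beta$, choose $(a_1,\dots,a_4)$ uniformly in
$C_\beta^4$ subject to $a_1-a_2+a_3-a_4=0$. Then choose the $\omega_j$
independently, conditioned on $\beta$ and on $k_1(\omega_j)=a_j$. This measure
is invariant, and any three of the $\omega_j$ are independent over $\B$. Put
$$s=k_2(\omega_1)-k_2(\omega_2)+k_2(\omega_3),\qquad \zeta=s-k_2(\omega_4).$$
Then $\EE(\psi(\zeta)\mid\beta)=\sum_\chi|\widehat\Phi_\beta(\chi)|^4$, which is
positive on $D$. We can therefore pass to an ergodic component in which
$\EE[1_D\psi(\zeta)]\ne0$ and any three of the $\omega_j$ keep their law. In
this component $\cl\B$ may be larger than $\B$. By (b), however, any three of
the $\omega_j$ are jointly independent of $\cl\B$ over $\B$.

The extension $\B\vee s$ is isomorphic to $\B\vee k_2$, so it is small over
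$\B$. We have $\EE(\psi(s)\mid\cl\B)=0$ on $D$, whereas
$\EE[1_D\psi(s)\overline{\psi(k_2(\omega_4))}]\ne0$. As
$k_2(\omega_4)\in\cl{\B\vee x(\omega_4)}$, property (iii) shows that $s$ lies in
this closure, and therefore so does $\zeta$. In the same way
$\zeta\in\cl{\B\vee x(\omega_1)}$. By (i), $\zeta\in\cl\B$. Now
$$k(\omega_4)=k(\omega_3)+t,\qquad t=k(\omega_1)-k(\omega_2)-(0,\zeta).$$
Given $\cl\B$, $\omega_1$ and $\omega_2$, the element $t$ is fixed, and both
$k(\omega_3)$ and $k(\omega_4)$ have law $\eta_\beta$. So $t$ lies in the
stabilizer of $\eta_\beta$. Conditioning only on $\cl\B$ and $\omega_2$, we see
that $\eta_\beta$, the law of $k(\omega_1)$, is carried by one coset of its
stabilizer. Hence it is flat.

\step{5. Removing the base.}
Fix an orthonormal basis $(f_j)$ of the space $L^2_0(\mu)$ of functions of mean
zero, and define the energy of a model as
$$\sum_j2^{-j}\,\|\EE(f_j(x)\mid\B\vee k)\|_2^2.$$
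Its supremum is positive by Step 3. It is attained, by Step 4 applied to a
maximizing sequence. Fix a model of maximal energy. Let $\theta_\beta$ be the
law of $(x,k)$ given $\beta$, and let $J_\beta f(a)$ be the conditional
expectation of $f(x)$ given $k=a$ under $\theta_\beta$. Since $x$ is independent
of $\B$, $J_\beta$ is a Markov operator defined on $L^2(\mu)$. From
$\theta_{S\beta}=(T\times\sigma)_*\theta_\beta$ we get
$J_{S\beta}f(\sigma a)=J_\beta(f\circ T)(a)$.

Apply Step 4 to two instances of this model, joining their bases by
$\beta_1=\beta$, $\beta_2=S\beta$. The energy cannot increase. So for every $j$,
the projection of $f_j(x)$ on $\B\vee k_1\vee k_2$ equals its projections on
both $\B_1\vee k_1$ and $\B_2\vee k_2$. That is, for $f=f_j$,
\begin{equation}\label{six}
J_\beta f(k_1)=J_{S\beta}f(k_2)=J_\beta(f\circ T)(\sigma^{-1}k_2)
\quad\hbox{almost surely.}
\end{equation}

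Fix a typical point of the new base at which $J=J_\beta$ is non-zero on
$L^2_0(\mu)$. Let $\rho$ be the conditional law of $(\sigma^{-1}k_2,k_1)$ at
this point. It is the Haar measure of a coset $R\subset\Gamma^2$, and both its
marginals are the $\Gamma$-marginal of $\theta_\beta$. Let
$a=(a_j)_{j\in\mathbb Z}$ be the stationary Markov chain in which
$(a_j,a_{j+1})$ has law $\rho$. Its law is carried by
$$L=\{a\in\Gamma^{\mathbb Z}:\ (a_j,a_{j+1})\in R\ \hbox{ for all } j\},$$
which is a coset of a closed subgroup $G$. Translating $a$ by an element of $G$
gives a Markov chain with the same laws of consecutive pairs. So the law of $a$
is the Haar measure of $L$.

Let $\tau$ be the shift, which preserves $L$ and $G$, and put $Qf(a)=Jf(a_0)$.
By (\ref{six}), extended by linearity and continuity,
$$Q(f\circ T)=J(f\circ T)(a_0)=Jf(a_1)=(Qf)\circ\tau.$$
Thus $Q$ is the Markov operator of a non-product joining of $T$ with the affine
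system $(L,\tau)$.

\step{6. The contradiction.}
Let $\Delta$ be the group of characters of $G$ which are annihilated by
$(\tau^m-1)^r$ for some $m,r\ge1$, and let $G_0\subset G$ be its annihilator.
The dual group $\widehat G/\Delta$ of $G_0$ has no non-zero periodic element. So
$\tau$ is ergodic on $G_0$, and by Rokhlin's theorem \cite{Ro} it has completely
positive entropy there. Hence $(G_0,\tau)$ is disjoint from every system of zero
entropy (see \cite{G}).

Take $a\in L$ and $h\in G_0$ independent and Haar distributed. Given them,
choose $x$ and $x'$ independently, coupled by $Q$ with $a$ and $a+h$
respectively. This defines an invariant measure. The pair $(x,x')$ has zero
entropy by Step 1, so it is independent of $h$. Therefore the continuous
function
$$h\longmapsto\EE\bigl(f(x)\overline{f(x')}\mid h\bigr)
=\int_L Qf(a)\,\overline{Qf(a+h)}\,da$$
is constant, and $Qf$ is $G_0$-invariant. Fixing $a_*\in L$, we see that $Qf$
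lies in the closed span of the functions $\xi(a)=\chi(a-a_*)$, $\chi\in\Delta$.

For such a $\xi$ and suitable $m$, iterating
$\xi\mapsto\overline\xi\cdot(\xi\circ\tau^m)$ leads to a constant. So in almost
every $(T\times\tau)^m$-ergodic component of the joining, $\xi$ is measurable
for a distal factor. This factor is independent of $X$, because $T^m$ is weakly
mixing. Hence $\langle Qf,\xi\rangle=0$ for $f\in L^2_0(\mu)$. Thus $Q$ vanishes
on $L^2_0(\mu)$, contrary to Step 5.

\null\hfill$\blacksquare$

{\em Consequences.\ }
Let $T$ be as in the theorem. By (ii), non-independence is an equivalence
relation on the coordinates of any ergodic self-joining, and by the theorem,
representatives of its classes are jointly independent. So the joining is a
distal extension of a Cartesian power of $T$, each remaining coordinate being
distal over a single representative.

Ryzhikov \cite{Ry94} proved that a pairwise independent joining of a PID
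automorphism with two arbitrary automorphisms is a product. So if $T$ is
disjoint from $R_1$ and from $R_2$, it is disjoint from $R_1\times R_2$.

Lema\'nczyk, Parreau and Roy \cite{LPR} proved that distally simple systems are
disjoint from the ergodic systems generated by infinitely divisible stationary
processes. For weakly mixing automorphisms, their conclusion now holds under the
two-fold hypothesis alone.

\end{document}
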